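\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\hf}{\tfrac12}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Luther--Peschel exponent of the XXZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the transverse spin correlation in the ground state of the XXZ spin-$\frac12$ chain with anisotropy $\Delta=\cos\gamma\in(-1,1)$ is asymptotic to $Ar^{-\eta}$, with $\eta=1-\gamma/\pi$ and $A>0$. This was predicted by Luther and Peschel in 1975. We also show that the corresponding two-point function of the six-vertex model is asymptotically rotation invariant. The main tool is an isometry that inserts two sites with prescribed rapidities into the infinite chain. It continues analytically to the spin flip operator, and its reflection equations determine the exponent.
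\end{abstract}

\maketitle

\section{Introduction}

In \cite{LP} Luther and Peschel predicted how correlations decay in the ground state $\Omega_N$ of the periodic XXZ chain
\begin{equation}\label{ham}
H_N=-\sum_{j=1}^N\bigl(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}-\Delta\,\sigma^z_j\sigma^z_{j+1}\bigr),\qquad \Delta=\cos\gamma,\quad 0<\gamma<\pi .
\end{equation}
Here $N$ is even, and rotating every second spin gives the usual antiferromagnetic signs. For the dominant, transverse correlation the prediction is
\begin{equation}\label{LP}
\lim_{N\to\infty}\langle\Omega_N,\sigma^+_1\sigma^-_{r+1}\Omega_N\rangle\sim A\,r^{-\eta}\quad(r\to\infty),\qquad \eta=1-\frac\gamma\pi ,
\end{equation}
with $A>0$. It is a basic example of a critical exponent that varies continuously with the interaction, and a starting point of Haldane's theory of Luttinger liquids \cite{Hal}. In this paper we prove \eqref{LP} for every $\Delta\in(-1,1)$, see Theorem \ref{main}.

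To our knowledge \eqref{LP} was known only at the free fermion point $\Delta=0$, by the work of McCoy \cite{McC}. It is recorded as a conjecture in the recent paper \cite{Ry}. For small $|\Delta|$ the longitudinal correlation was analysed by Benfatto and Mastropietro \cite{BM}. There are multiple integral formulas for correlations at fixed distance \cite{JM2,KMT2}, for which Kozlowski \cite{Koz} justified the thermodynamic limit. The derivations of long distance asymptotics from the Bethe ansatz, such as \cite{KKMST}, rest on unproved assumptions. On the probabilistic side, the height function of the six-vertex model converges to the Gaussian free field for $\frac12\le\Delta\le1$ in our sign convention, by the work of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM}; see also \cite{ADHLM}. We do not use these results.

Up to constants, $H_N$ is the sum of the generators $e_j$ of the affine Temperley-Lieb algebra. Al Qasimi and Stokman \cite{AS} compared modules of different sizes over these algebras by inserting an undercrossing arc, and their maps relate ground states of the dense loop model of different sizes \cite{ANS,FZJZ}. An under- or overcrossing arc is a site of infinite rapidity. Our proof rests on the insertion of sites of \emph{finite} rapidity.

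We first show that the ground state of the infinite chain does not depend on how it is approximated. For this we use the reduced quantum Knizhnik-Zamolodchikov equation \cite{BJMST,AK}, and prove a uniqueness theorem for its bounded solutions. In the resulting Hilbert space we construct an operator $\Phi(u)$ that is holomorphic and bounded for $0<\Re u<1$. For $u=ix$ it is an isometry inserting two sites of rapidities $\pm ix$, and for $u=\frac12$ one of its components flips a spin. It is a rigorous version, in the massless regime, of a product of two of the vertex operators of Jimbo and Miwa \cite{JM1,JM2}.

On states of energy $O(1/r)$ the relevant component of $\Phi(u)$ solves a scalar Riemann-Hilbert problem as long as $e^{\pi|\Im u|}\ll r$. The solution grows like $e^{\pi\eta|\Im u|/2}$. Since $\Phi$ is bounded, its value at $u=\frac12$ on these states is $O(r^{-\eta/2})$. This gives the upper bound in \eqref{LP}. The uniqueness theorem then gives the existence of $A$, and an exactly computable overlap gives $A>0$.

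Besides standard Yang-Baxter algebra we use two published results: the free energy of the six-vertex model \cite{Lieb,DKKMT}, and the completeness of the Bethe ansatz for generic parameters \cite{TV}. We do not determine the value of $A$, for which Lukyanov and Zamolodchikov \cite{LZ} have conjectured a formula.

Section \ref{s2} contains the main theorem and estimates for transfer matrices. We construct the infinite chain in Section \ref{s3} and the operator $\Phi$ in Section \ref{s4}. We prove that $A$ exists in Section \ref{s5} and that it is positive in Section \ref{s6}. Section \ref{s7} treats the six-vertex model.

\section{The transfer matrix of the XXZ chain}\label{s2}

Fix $\gamma\in(0,\pi)$. All constants may depend on $\gamma$. By the Perron-Frobenius theorem $H_N$ has a unique positive normalised ground state $\Omega_N$ of zero magnetisation. It is the ground state of $H_N$, see \cite{AL}.

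\begin{theorem}\label{main}
The limit $G(r)=\lim_N\langle\Omega_N,\sigma^+_1\sigma^-_{r+1}\Omega_N\rangle$ over even $N$ exists, and $r^\eta G(r)$ converges to a number $A\in(0,\infty)$ as $r\to\infty$.
\end{theorem}

Set $P=\pi/\gamma$, $\delta=\min(1,P-1)$, $S=\{0\le\Re u\le1\}$, $s(u)=\sin(\gamma u)/\sin\gamma$ and
\[
\kappa(u)=s(1-u)\exp\int_0^\infty\frac{\sinh((P-1)k)\sinh(2uk)}{k\sinh(Pk)\cosh k}\,dk\qquad(|\Re u|<1).
\]
Then $\kappa(u)=\kappa(1-u)$ and $\kappa(u)\kappa(-u)=s(1-u)s(1+u)$. So $\kappa$ is meromorphic, and its zeros and poles lie in $\mathbb R\setminus(-\delta,1+\delta)$. Let $V=\mathbb C^2$ have basis $|\pm\rangle$, and write $\bar a=-a$ for signs $a$. The matrix
\[
R(u)=\frac1{\kappa(u)}\begin{pmatrix}s(1-u)&&&\\&s(u)&1&\\&1&s(u)&\\&&&s(1-u)\end{pmatrix}
\]
on $V\otimes V$ satisfies the Yang-Baxter equation and $R(u)R(-u)=1$. It is unitary for $u\in i\mathbb R$, and $R(0)$ is the flip. Write $\check R(u)=R(0)R(u)$. Shifting the contour in the integral gives, for bounded $\Re u$ and $\Im u\ge1$,
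\begin{equation}\label{expR}
R(u)=Z+\sum_{0<k\gamma<\pi/2}R^{(k)}e^{ik\gamma u}+O(e^{-\pi\Im u/2}),\qquad Z=e^{-i\pi\eta\,\sigma^z\otimes\sigma^z/2},
\end{equation}
where $k$ runs over integers. In particular $R(u)=Z+O(e^{-\varepsilon\Im u})$ with $\varepsilon=\min(\gamma,\pi/2)$.

A \emph{ring} is a list of sites $j_1,\dots,j_N$, each carrying a copy of $V$ and a rapidity $\beta_j\in i\mathbb R$. Its monodromy matrix is
\[
\cT_0(u)=R_{0j_N}(u-\beta_{j_N})\cdots R_{0j_1}(u-\beta_{j_1}).
\]
Write $\cT_{ab}(u)$ for its entries, $\cT(u;X)=\tr(X\cT(u))$ for a $2\times2$ matrix $X$, and $t(u)=\cT(u;1)$ for the transfer matrix. With $X^\vee_{ab}=X_{\bar b\bar a}$, crossing symmetry gives
\begin{equation}\label{cross}
\cT(u+1)=(\cT(u)^{-1})^\vee,\qquad \cT_{ab}(u)^*=\cT_{\bar a\bar b}(1-\bar u).
\end{equation}
So the $t(u)$ are commuting normal operators. Unitarity, \eqref{cross} and the maximum principle give
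\begin{equation}\label{bound}
\|\cT_{ab}(u)\|\le1\qquad(u\in S).
\end{equation}
Put $\mathsf X(\mu)=\sum_{a,b}|a\bar b\rangle\otimes\cT_{ab}(\mu)$. The Yang-Baxter equation then takes the form
\begin{equation}\label{RTT}
\mathsf X(\mu)\cT_0(u)=R_{01}(u-\mu)\,\cT_0(u)\,R_{02}(u-\mu+1)\,\mathsf X(\mu).
\end{equation}
We say that $\mathsf X(\mu)$ creates two \emph{legs}, of rapidities $\mu$ and $\mu-1$.

Let $I=(j_1,\dots,j_n)$ consist of the first $n$ sites and $J$ of the others, so that $\cT=\cT^J\cT^I$. Put $t(I)=\prod_{j\in I}t(\beta_j)$. The solution of the quantum inverse problem \cite{KMT1} reads
\begin{equation}\label{inverse}
\begin{split}
t(I)&=\cT^J_{j_1}(\beta_{j_1})\cdots\cT^J_{j_n}(\beta_{j_n}),\\
X^{(1)}_{j_1}\cdots X^{(n)}_{j_n}\,t(I)&=\cT(\beta_{j_1};X^{(1)})\cdots\cT(\beta_{j_n};X^{(n)}).
\end{split}
\end{equation}

A \emph{long sequence} is a sequence of rings obtained from a fixed ring by appending $N_*\to\infty$ sites of a fixed rapidity $\beta_*$. The next lemma is a quantitative form of the inversion relation, cf. \cite{Bax}.

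\begin{lemma}\label{fusion}
Along a long sequence
\[
\cT(u;X)\cT(u+1;Y)-t(u)\cT(u+1;YX^\vee)\to0,\qquad t(u)t(u+1)\to1
\]
in norm, locally uniformly for $|\Re u|<\delta/2$.
\end{lemma}
\begin{proof}
Let $c_\pm=|{+-}\rangle\pm|{-+}\rangle$. The operator $R_{1j}(u)R_{2j}(u+1)$ is the identity on $c_+\otimes V$. On the quotient it is $s(u)/(s(1-u)s(1+u))$ times a direct sum of the blocks
\[
-s(1-u),\qquad\begin{pmatrix}s(1+u)&1\\-2\Delta&-s(u)\end{pmatrix}.
\]
These act on $|{++}\rangle|+\rangle$ and on $|{++}\rangle|-\rangle$, $|{+-}\rangle|+\rangle$ respectively, and on the spin reversals of these vectors.

Suppose $\Delta\ne0$. Rescale the class of $|{+-}\rangle$ so that both off-diagonal entries have modulus $|2\Delta|^{1/2}$. On the line $\Re u=-\operatorname{sgn}(\Delta)\delta/2$ we have $s(1+u)=-\operatorname{sgn}(\Delta)\overline{s(u)}$ and $|s(1-u)|^2=|s(u)|^2+2|\Delta|$. So the quotient operator is unitary there. Partial transposition interchanges the roles of $s(1+u)$ and $-s(1-u)$, and gives a unitary operator on the opposite line.

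Hence the entries of the operator induced by $\cT_1(u)\cT_2(u+1)$ on the quotient are bounded on both lines, uniformly in the ring. They vanish to order $N_*$ at $\beta_*$. By the maximum principle they are $O(|\tan(\pi(u-\beta_*)/2\delta)|^{N_*})$ between the lines. For $\Delta=0$ we rescale so that the nonzero off-diagonal entry is $1/N_*$, and obtain the same bound with an extra factor $N_*$.

Thus $\cT_1(u)\cT_2(u+1)=c_+\ell+o(1)$ for an operator valued covector $\ell$ with $\ell c_+=1$. Now use $(X\otimes Y)c_+=(1\otimes YX^\vee)c_+$.
\end{proof}

For $\beta\in i\mathbb R$ it follows that, up to $o(1)$, the operator $t(\beta)$ is unitary and
\begin{equation}\label{fusion2}
\begin{split}
\cT(\beta+1;X^\vee)&=t(\beta)^{-1}\cT(\beta;X)t(\beta)^{-1},\\
\cT(\beta+1;X^\vee)\cT(\beta;Y)&=t(\beta)^{-1}\cT(\beta;XY).
\end{split}
\end{equation}

\begin{definition}
Let $\fX$ be the set of holomorphic functions $\Lambda$ on $-\delta/2<\Re u<1+\delta/2$ such that $|\Lambda|\le1$ on $S$, $\Lambda(1-\bar u)=\overline{\Lambda(u)}$, and $\Lambda(u)\Lambda(u+1)=1$ for $|\Re u|<\delta/2$.
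\end{definition}

\begin{lemma}\label{limits}
Let $\Lambda_k(u)$ be eigenvalues of $t(u)$ along a long sequence. Then a subsequence converges either to $0$ in the interior of $S$, or locally uniformly to an element of $\fX$.
\end{lemma}
\begin{proof}
By \eqref{bound} a subsequence converges in the interior of $S$. Suppose the limit is nonzero. The nonnegative superharmonic functions $\log2-\log|\Lambda_k|$ are then bounded at one point, hence bounded in $L^1$ on bounded subsets of $S$. By Lemma \ref{fusion}, on compact subsets of $|\Re u|<\delta/2$ and of $|\Re u-1|<\delta/2$ the functions $\log|\Lambda_k|$ are eventually harmonic and bounded in $L^1$. So they are locally bounded there, and the convergence extends to the wider strip. The limit has modulus $1$ on $\partial S$, hence at most $1$ on $S$.
\end{proof}

A \emph{vacuum} of a long sequence is a sequence of unit joint eigenvectors of the $t(u)$ and of the magnetisation whose eigenvalues tend to the constant $1$ or to the constant $-1$. In the second case we change the sign of the last factor of $\cT$, which affects none of the identities above. So the limit is always $1$.

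\begin{lemma}\label{vacua}
The vectors $\Omega_N$ form a vacuum of the even rings with all rapidities zero. Every long sequence in which each rapidity occurs an even number of times has a subsequence with a vacuum.
\end{lemma}
\begin{proof}
Write $t_N$ for the transfer matrix of $N$ sites of rapidity $0$. It commutes with $H_N$. Let $\Lambda_N$ be its eigenvalue on $\Omega_N$. Lieb's formula \cite{Lieb} for the free energy, proved for all $\Delta\in(-1,1)$ in \cite{DKKMT}, states that $\|t_N(\hf)\|^{1/N}\to1$ along even $N$. Reading a torus in its two directions gives, for any ring,
\[
\tr t(\hf)^M=\tr\prod_jt_M(\hf-\beta_j).
\]
The factors on the right are self-adjoint and commute. So the product is nonnegative if all multiplicities are even. Letting $M\to\infty$ through even values gives $\|t_N(\hf)\|\ge1$.

Reverse the order and the spins of one half of the ring. By crossing symmetry $t_N(\hf)$ becomes a sum of terms $K\otimes K$ with $K$ real, that is, a completely positive map on matrices. Its norm is therefore an eigenvalue with a positive semidefinite eigenmatrix. This matrix has nonzero trace, hence a nonzero component of zero magnetisation. By the Perron-Frobenius theorem $\Lambda_N(\hf)=\|t_N(\hf)\|\ge1$. Lemma \ref{limits} and the maximum principle give $\Lambda_N\to1$.

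For a general ring with even multiplicities the trace is at least $\prod_j\Lambda_M(\hf-\beta_j)$, which tends to $1$. So $\|t(\hf)\|\ge1$, and we conclude in the same way.
\end{proof}

For $\Lambda\in\fX$ and a small constant $\delta_0>0$ define the \emph{gap}
\[
g=\min\{|j| \,:\, j\in\mathbb Z,\ \Lambda(\hf+ij)^2<1-\delta_0\}\in\{0,1,\dots,\infty\}.
\]
One may think of $e^{-\pi g}$ as the energy of $\Lambda$.

\begin{lemma}\label{gap}
If $\delta_0$ is small enough, then the following holds uniformly on $\fX$. There are a sign $\sigma$ and numbers $p_\pm\ge0$ with $p_++p_-\asymp e^{-\pi g}$ such that
\begin{equation}\label{lowenergy}
\log\bigl(\sigma\Lambda(\hf+v)\bigr)=-p_+e^{-i\pi v}-p_-e^{i\pi v}+O(e^{-3\pi(g-|\Im v|)})
\end{equation}
for $|\Re v|\le\hf$ and $|\Im v|\le g-1$. Moreover
\begin{equation}\label{gapbounds}
|\Lambda(u)-\sigma|\le Ce^{-\pi(g-|\Im u|)}\quad(u\in S),\qquad |\Lambda(\hf)|\le\exp(-ce^{-\pi g}).
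\end{equation}
\end{lemma}
\begin{proof}
We may assume $g\ge1$. All zeros of $\Lambda$ satisfy $\delta/2\le\Re u\le1-\delta/2$. By the Schwarz-Pick lemma none has $|\Im u|\le g+1$, provided $\delta_0$ is small. On this rectangle $-\log|\Lambda|$ is nonnegative, harmonic, symmetric about $\Re u=\hf$ and zero on the vertical sides. By Harnack's inequality it is bounded for $|\Im u|\le g$. If $g=\infty$ it therefore vanishes. Otherwise expand it as
\[
\sum_{k\text{ odd}}\cos(k\pi\Re v)\bigl(a_ke^{k\pi\Im v}+b_ke^{-k\pi\Im v}\bigr),\qquad |a_k|,|b_k|\le Ce^{-k\pi g}.
\]
The term $k=1$ is nonnegative at $\Im v=\pm g$, and of order one at one of these two heights. So \eqref{lowenergy} holds with $p_+$ and $p_-$ the positive parts of $a_1$ and $b_1$. This implies \eqref{gapbounds}, where for bounded $g$ the second inequality follows from the Schwarz-Pick lemma.
\end{proof}

\section{The infinite chain}\label{s3}

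For a vacuum $\Omega$ of a long sequence let
\[
D_n(\lambda_1,\dots,\lambda_n)=\langle\Omega,\cT_1(\lambda_1)\cdots\cT_n(\lambda_n)\Omega\rangle\in\operatorname{End}(V^{\otimes n}).
\]

\begin{theorem}\label{unique}
{\bf (i)} The functions $D_n$ converge locally uniformly on $S^n$. The limit, again denoted $D_n$, depends neither on the long sequence nor on the vacuum.

{\bf (ii)} For each choice of signs, $D_n(\lambda_1\pm ix,\dots,\lambda_n\pm ix)$ converges locally uniformly on $S^n$ as $x\to\infty$.
\end{theorem}
\begin{proof}
\emph{The difference equation.} Write $u=\lambda_1$ and $\chi=\mathsf X(\lambda_2)\cdots\mathsf X(\lambda_n)\Omega$. Let $\mathsf W=V^{\otimes(2n-2)}$ be the space of legs, and $D_{ab}(u)=\langle\Omega,\cT_{ab}(u)\chi\rangle\in\mathsf W$. Moving $t(u)$ from $\Omega$ to the left with \eqref{RTT} gives
\begin{equation}\label{dressed}
\Lambda(u)\chi=\tr_0\bigl(\cT_0(u)\cM_0(u)\bigr)\chi .
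\end{equation}
Here $\cM$ is the monodromy matrix of the legs. It is a trigonometric polynomial divided by $\prod_js(1+u-\lambda_j)s(1-u+\lambda_j)$, and it is bounded away from its poles. Insert \eqref{dressed} at $u+1$ into $D_{ab}(u)$ and apply Lemma \ref{fusion}. This gives
\begin{equation}\label{rqkz}
\begin{split}
D_{\bar b\bar a}(u)&=\sum_c\cM_{cb}(u+1)D_{ac}(u+1),\\
D_{ac}(u+1)&=\sum_b\cM_{\bar c\bar b}(u)D_{\bar b\bar a}(u)
\end{split}
\end{equation}
for $|\Re u|<\delta/2$ away from the poles, up to a factor $1+o(1)$ and an additive error $o(1)$. The two lines are equivalent by \eqref{cross} for $\cM$.

\emph{Compactness.} The entries of $D_n$ are at most $1$ on $S^n$. For $\lambda_2,\dots,\lambda_n\in S$, \eqref{rqkz} bounds $D(u)$ on $-\delta/2<\Re u<1+\delta/2$ at a fixed distance from the poles. The maximum principle on circles avoiding the poles removes this restriction. The Yang-Baxter equation brings any other variable to the first place, at the cost of a matrix with poles of the same kind. So on each compact subset of $S^n$ the $D_n$ are eventually Lipschitz, with a constant depending only on $n$. Hence subsequential limits exist in {\bf (i)}, and subsequently in {\bf (ii)}.

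We prove both parts by induction on $n$, by showing that the difference $d$ of two subsequential limits vanishes. It is bounded on $S^n$ and satisfies \eqref{rqkz} for $u\in i\mathbb R$. In case {\bf (ii)} we assume that $\lambda_1$ carries the plus sign; otherwise interchange $i\infty$ and $-i\infty$ below. The factors of $\cM$ that belong to variables with a minus sign have then become $Z$. From now on $j$ runs over the other variables among $\lambda_2,\dots,\lambda_n$, and $m$ is their number.

\emph{Zeros and poles.} Equation \eqref{rqkz} continues $d$ meromorphically in $u$, with poles on hyperplanes $u-\lambda_j=c$, $c\in\mathbb R$. For $|c|<1$ such a hyperplane meets the interior of $S^n$, so it is not a pole.

Suppose $u=\lambda_j\pm1$ with both points on $\partial S$. Move the $j$th factor to the second place. Then Lemma \ref{fusion} and \eqref{fusion2} express $D_n$ through $D_{n-1}$, so $d=0$ there. By \eqref{rqkz} and analytic continuation in $\lambda_j$, it vanishes at $u=\lambda_j\pm1$ for all $\lambda_j$.

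It suffices to show that $d=0$ when $\lambda_2,\dots,\lambda_n$ are distinct points of $\hf+i\mathbb R$, which we now fix. For $|\Re u-\hf|<P-1$ the poles of $\cM$ that occur in the continuation are the simple poles $\lambda_j\pm1$, and $d$ vanishes there. Hence $d(u)$ is holomorphic for $|\Re u-\hf|<P$.

\emph{Reduction to Baxter's equation.} By induction $d_{++}+d_{--}=0$, so that $d_{\bar b\bar a}=-ab\,d_{ab}$. Add the expressions for $d_{ab}(u-1)$ and $d_{ab}(u+1)$ given by \eqref{rqkz}. The off-diagonal entries of $\cM$ cancel, as in \cite{CT}, and
\[
d_{ab}(u+1)+d_{ab}(u-1)=-ab\,\tr\cM(u)\,d_{ab}(u).
\]
Suppose $d_{ab}\neq0$. It takes values in the subspace of $\mathsf W$ where the spins add up to $b-a$. Triangularise the commuting operators $\tr\cM(u)$ on this subspace, and let $y$ be the first coordinate of $d_{ab}$ that is not identically zero. Then
\begin{equation}\label{baxter}
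y(u+1)+y(u-1)=L(u)y(u),
\end{equation}
where $-abL$ is an eigenvalue of $\tr\cM$. By \eqref{expR}, $L(i\infty)$ equals $-2$ if $a=b$ and $2\cos\pi\eta$ otherwise. In particular
\begin{equation}\label{nottwo}
L(i\infty)\ne2 .
\end{equation}

The eigenvalue is that of a twisted six-vertex transfer matrix on $2m$ sites, with a twist of modulus one coming from the factors $Z$. For generic parameters the Bethe vectors form a basis \cite{TV}. So every eigenvalue has a Baxter polynomial $Q$, and by spin reversal we may take it to have at most $m$ roots per period. This passes to all parameters by normalising $Q$ and taking a limit. For our legs Baxter's relation says that \eqref{baxter} has a solution
\[
q(u)=e^{i\alpha u}\,\frac{\prod_{l=1}^{m'}s(u-v_l)}{\prod_js(u-\lambda_j)},\qquad\alpha\in\mathbb R,\quad m'\le m .
\]
As $u\to\pm i\infty$ it behaves like $e^{i\alpha_\pm u}$, where $\alpha_+-\alpha_-=2\gamma(m-m')\ge0$. By \eqref{nottwo} we have $\alpha_+\notin2\pi\mathbb Z$.

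\emph{The contradiction.} The Wronskian $y(u+1)q(u)-y(u)q(u+1)$ is $1$-periodic. It has no poles in $|\Re u|\le\hf$, because $y(\lambda_j\pm1)=0$. Since $y$ is bounded at infinity in vertical strips, each of its Fourier modes $e^{2\pi iku}$ satisfies $\alpha_+\le2\pi k\le\alpha_-$. So the Wronskian is zero, and $y=qf$ with $f$ a rational function of $e^{2\pi iu}$.

Let $z$ be the number of zeros minus the number of poles of $f$ per period. Then $y$ behaves like $e^{i\alpha'_\pm u}$ at $\pm i\infty$, with $\alpha'_+\equiv\alpha_+$ modulo $2\pi$ and
\[
\alpha'_--\alpha'_+=2\gamma(m'-m+Pz).
\]
Count zeros minus poles of $y$ in the strip $c\le\Re u<c+P$, and average over $c\in[-P/2,1-P/2]$. The result is $m'-m+Pz$. It is nonnegative, since $y$ has no poles in these strips. Boundedness of $y$ gives $\alpha'_+\ge0\ge\alpha'_-$. Hence $\alpha'_+=0$, which is a contradiction.
\end{proof}

The limits $D_n$ define a positive functional on words in the $\cT_{ab}(u)$, $u\in S$, with the involution \eqref{cross}. Let $\cH$ be its GNS space and $\Omega$ the cyclic vector. On $\cH$ the $\cT_{ab}(u)$ are strongly continuous on $S$ and holomorphic inside, and $t(u)\Omega=\Omega$. Every polynomial identity that holds up to $o(1)$ along some long sequence with a vacuum holds on $\cH$. For instance, $\cT(\beta;X)$ has norm one for unitary $X$ and $\beta\in i\mathbb R$ by Lemma \ref{fusion}. Convexity and the maximum principle then give
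\begin{equation}\label{bound2}
\|\cT(u;X)\|\le\|X\|\qquad(u\in S).
\end{equation}

Every point of the joint spectrum of countably many $t(u)$ on $\cH$ is a limit of joint eigenvalues on rings. By Lemma \ref{limits} it is given by an element of $\fX$, or it vanishes at all interior points. In the second case we put $g=0$. In this way $g$ becomes an operator on $\cH$, and Lemma \ref{gap} can be used in the functional calculus.

Shifting all rapidities shows that $D_n$ is invariant under simultaneous imaginary translations. So $\langle\Omega,\cT_{-+}(u)t(u)^r\cT_{+-}(u)\Omega\rangle$ is constant on $S$. By \eqref{inverse} its value at $u=0$ is $G(r+1)$. Thus $G$ exists, and
\begin{equation}\label{spectral}
G(r+1)=\langle\psi,T^r\psi\rangle,\qquad T=t(\hf),\quad\psi=\cT_{+-}(\hf)\Omega .
\end{equation}

\section{The site insertion operator}\label{s4}

The eigenvalues of $\check R(u)$ on $|{\pm\pm}\rangle$ and on $c_\pm$ are
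\[
\rho_0(u)=\frac{s(1-u)}{\kappa(u)},\qquad\rho_+(u)=\rho_0(u)\frac{\sin\frac\gamma2(1+u)}{\sin\frac\gamma2(1-u)},\qquad\rho_-(u)=\rho_0(u)\frac{\cos\frac\gamma2(1+u)}{\cos\frac\gamma2(1-u)} .
\]
For each of them write $\rho(2ix)=e^{i\vartheta(x)}$ with $\vartheta$ continuous and odd. As $x\to\infty$, the phase converges exponentially fast to $-\pi\eta/2$, $\pi\eta/2$ and $\pi\eta/2-\pi$ respectively.

Let $F$ be the zero-free holomorphic function on $S$ with $F(\hf)=1$ whose argument is the bounded harmonic function with values $-\vartheta(x)/2$ at $ix$ and $\vartheta(x)/2$ at $1+ix$. For $\beta\in i\mathbb R$,
\begin{equation}\label{Feq}
F(u)=F(1-u)=\overline{F(\bar u)},\qquad F(-\beta)=F(1+\beta)=\rho(2\beta)F(\beta).
\end{equation}
Denote the three functions by $F_0$, $F_+$ and $F_-$. As $x=|\Im u|\to\infty$ in $S$,
\begin{equation}\label{Fasym}
|F_0|\sim C_0e^{\pi\eta x/2},\qquad|F_+|\sim C_+e^{-\pi\eta x/2},\qquad|F_-|\sim C_-e^{\pi(1-\eta/2)x}
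\end{equation}
with positive constants.

For $\beta\in i\mathbb R$ we add two sites of rapidities $\beta$ and $-\beta$ by setting
\[
\cT^\beta_0(\lambda)=\cT_0(\lambda)R_{02}(\lambda+\beta)R_{01}(\lambda-\beta),\qquad t^\beta=\tr\cT^\beta
\]
on $V\otimes V\otimes\cH$. We write $\Phi^\ba$, $\ba\in\{\pm\}^2$, for the components of an operator $\Phi:\cH\to V\otimes V\otimes\cH$.

\begin{theorem}\label{vertex}
There is a bounded holomorphic family $\Phi(u):\cH\to V\otimes V\otimes\cH$, $0<\Re u<1$, that preserves total magnetisation and has the following properties.
\begin{enumerate}
\item[{\bf a.}] $\Phi(\hf)=\mathsf X(\hf)$ and $\Phi^\ba(u)^*=\Phi^{\bar\ba}(1-\bar u)$.
\item[{\bf b.}] For almost all $\beta\in i\mathbb R$ the boundary value is $\Phi(\beta)=U(\beta)t(\beta)$, where $U(\beta)$ is an isometry satisfying
\[
U(\beta)\cT(\lambda)=\cT^\beta(\lambda)U(\beta)\quad(\lambda\in S),\qquad U(-\beta)=\check R(2\beta)U(\beta).
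\]
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Finite rings.} For a ring split into $I$ and $J$ put
\[
\cB_I^{a\bar b}(u)=\bigl(\cT^J(u)\,\cT^I(1-u)\bigr)_{ab}.
\]
These operators have norm at most $2$ on $S$ and satisfy {\bf a}. Let $\iota$ be the map $v\mapsto c_+\otimes v$. By \eqref{cross}, $\cB_I(\beta)=\cT^J_1(\beta)\cT^I_2(-\beta)^{-1}\iota$. Since $t^\beta(\beta)=\cT_1(\beta)R_{12}(2\beta)$, the Yang-Baxter equation gives
\begin{equation}\label{BW}
\cB_I(\beta)=\rho_+(2\beta)^{-1}t^\beta(\beta)W_I(\beta),\qquad W_I(\beta)=\bigl(\cT^I_1(\beta)\cT^I_2(-\beta)\bigr)^{-1}\iota .
\end{equation}
Apply the first line of \eqref{inverse} to the ring with and without the two added sites. This shows that
\begin{equation}\label{WI}
W_I(\beta)=t^\beta(I)\,\iota\,t(I)^{-1}.
\end{equation}
So $W_I$ is a polynomial in entries of monodromy matrices, and it is symmetric in the rapidities of $I$. From $\check R(2\beta)t^\beta=t^{-\beta}\check R(2\beta)$ we get
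\begin{equation}\label{Wrefl}
\check R(2\beta)W_I(\beta)=\rho_+(2\beta)W_I(-\beta).
\end{equation}

Let the first site $j$ of $I$ have rapidity $\lambda$, and put $E=R_{j2}(\lambda+\beta)R_{j1}(\lambda-\beta)$. Then $\cT(\lambda;X)t(\lambda)^{-1}=X_j$ and $\cT^\beta(\lambda;X)=E\,\cT(\lambda;X)$. By \eqref{BW} the operator $E^{-1}W_I(\beta)$ does not act on the site $j$. Hence
\begin{equation}\label{Wlocal}
W_I(\beta)\,\cT(\lambda;X)t(\lambda)^{-1}=\cT^\beta(\lambda;X)t^\beta(\lambda)^{-1}\,W_I(\beta).
\end{equation}

Fix $I$, and let $J$ consist of a copy of $I$ and a growing even number of sites of rapidity $0$. By Lemma \ref{vacua} and Theorem \ref{unique}, matrix elements of $\cB_I(u)$ between words applied to the vacuum converge on $\partial S$, hence on $S$. So $\cB_I$ is defined on $\cH$. It satisfies \eqref{WI}, \eqref{Wrefl} and the first formula in \eqref{BW}. By symmetry \eqref{Wlocal} holds for every rapidity $\lambda$ occurring in $I$.

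\emph{Averaging.} Enumerate $i\mathbb Q$. Average $\cB_I$ over the $k^k$ lists $I$ in which each of the first $k$ elements occurs between $1$ and $k$ times, and no other element occurs. Let $\cB$ be a weak-$*$ limit point of these bounded holomorphic functions as $k\to\infty$. Let $W$ be the corresponding limit of the averages of $W_I$.

By \eqref{WI} we have $t^\beta(\lambda)W(\beta)=W(\beta)t(\lambda)$ for all $\lambda\in i\mathbb Q$ and almost all $\beta$. Together with \eqref{Wlocal} this gives
\[
W(\beta)\cT(\lambda)=\cT^\beta(\lambda)W(\beta)
\]
for $\lambda\in i\mathbb Q$. The relation extends to $i\mathbb R$ by strong continuity and to $S$ by holomorphy. In particular $\cB(\beta)=\rho_+(2\beta)^{-1}W(\beta)t(\beta)$, and \eqref{Wrefl} holds for $W$.

\emph{Normalisation.} Let $\Pi$ and $\Pi^\beta$ be the projections on the vectors fixed by all $t(\lambda)$ and by all $t^\beta(\lambda)$ respectively. The mean ergodic theorem gives $W(\beta)\Pi=\Pi^\beta\iota\Pi$. The function $f(u)=\Pi\iota^*\cB(u)\Pi$ satisfies $f(\hf)=\Pi$ and, by \eqref{Wrefl} and {\bf a},
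\[
f(-\beta)=\rho_+(2\beta)^2f(\beta),\qquad f(1+\beta)=\rho_+(2\beta)^2f(1-\beta).
\]
So $f/F_+^2$ extends to an entire $2$-periodic function of size $O(e^{\pi\eta|\Im u|})$. Since $\eta<1$ it is constant. It follows that
\[
\Pi W(\beta)^*W(\beta)\Pi=\rho_+(2\beta)f(\beta)=|F_+(\beta)|^2\Pi .
\]
The operator $W^*W$ commutes with all $\cT_{ab}(\lambda)$, and $\Omega$ is cyclic. Hence $W^*W=|F_+|^2$.

Put $U(\beta)=W(\beta)/F_+(-\beta)$ and $\Phi=\cB/F_+$. Then {\bf a} and {\bf b} follow from \eqref{Feq}. The components of $\Phi$ have norm at most $1$ on $\partial S$, hence on $S$ by the Phragm\'en-Lindel\"of principle.
\end{proof}

Put $\xi(u)=\Phi(u)\Omega$. Theorem \ref{vertex} gives the reflection equations
\begin{equation}\label{refl}
\xi(-\beta)=\check R(2\beta)\xi(\beta),\qquad\xi(1+\beta)=\check R(2\beta)\,t(\beta)^{-1}t(-\beta)\,\xi(1-\beta).
\end{equation}
By the first, $\xi$ is holomorphic across $i\mathbb R$. So for every $\beta\in i\mathbb R$ it is a unit vector fixed by all $t^\beta(\lambda)$. Write $\psi_x=\xi^{++}(ix)$, and note that $\psi=\xi^{++}(\hf)$.

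Take the component $++$ of the identity $\xi(ix)=t^{ix}(\mu)\xi(ix)$. For $\mu\in\hf+i\mathbb R$ and $x\ge|\Im\mu|+1$, \eqref{expR} gives
\begin{equation}\label{tail}
(1-t(\mu))\psi_x=\sum_{a,b,\ba}c_{ab}^\ba\,\cT_{ab}(\mu)\xi^\ba(ix),\qquad|c^\ba_{ab}|\le Ce^{-\varepsilon(x-|\Im\mu|)} .
\end{equation}

\section{The existence of the amplitude}\label{s5}

We first show that $\psi_x$ and $\psi$ are proportional at low energy.

\begin{lemma}\label{plateau}
Let $\Theta\ge0$, and let $Y$ be a function of the $t(u)$, $0<\Re u<1$, which vanishes when they all do. Suppose that $|Y|\le C_1\min(1,e^{-\pi(\Theta-g)})$. Then
\[
\|Y\psi\|\le Ce^{-\pi\eta\Theta/2},\qquad\|Y\psi_x-F_0(ix)Y\psi\|\le Ce^{-\pi(\Theta-x)}\quad(x\ge0),
\]
where $C$ depends only on $C_1$.
\end{lemma}
\begin{proof}
By \eqref{refl}, $h=Y\xi^{++}/F_0$ extends to an even holomorphic function on $|\Re u|<1$. It tends to zero at infinity. Its jump is
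\[
k(y)=h(1+iy)-h(-1+iy)=Y\bigl(t(iy)^{-1}t(-iy)-1\bigr)\frac{\xi^{++}(1-iy)}{F_0(1-iy)} .
\]
By \eqref{gapbounds} and \eqref{Fasym},
\[
\|k(y)\|\le C\min(1,e^{-\pi(\Theta-|y|)})\,e^{-\pi\eta|y|/2}.
\]
Cauchy's formula gives $h(u)=\frac14\int_{\mathbb R}k(y)\tan\frac\pi2(u-iy)\,dy$. The kernel is bounded for $u=\hf$, which gives the first estimate. The kernels for $u=ix$ and $u=\hf$ differ by at most $C\min(1,e^{-\pi(|y|-x)})$. Hence $\|h(ix)-h(\hf)\|\le Ce^{-\pi(\Theta-x)}e^{-\pi\eta x/2}$, which gives the second.
\end{proof}

By \eqref{gapbounds} the lemma applies to $Y=T^n$ with $e^{\pi\Theta}=n$. In view of \eqref{spectral} this already proves $G(r)\le Cr^{-\eta}$.

\begin{proposition}\label{exists}
The limit $A=\lim_{r\to\infty}r^\eta G(r)$ exists and is finite.
\end{proposition}
\begin{proof}
Fix $\varrho\in(0,1)$ and define $x$ by $e^{\pi x}=\varrho r$. Apply Lemma \ref{plateau} to $T^{\lfloor r/2\rfloor}$ and $T^{\lceil r/2\rceil}$. We obtain
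\[
\bigl|\langle\psi_x,T^r\psi_x\rangle-|F_0(ix)|^2G(r+1)\bigr|\le C\varrho .
\]
Suppose that $\langle\psi_x,T^r\psi_x\rangle$ converges as $r\to\infty$ for each $\varrho$. By \eqref{Fasym} the upper and lower limits of $r^\eta G(r)$ then differ by $O(\varrho^{1-\eta})$, and the proposition follows on letting $\varrho\to0$.

To prove the convergence we replace $T^r$ by a bounded number of factors. Fix $k$, define $y>0$ by $2k\cosh\pi y=r$, and put $Y=t(\hf+iy)^kt(\hf-iy)^k$. Then $x-y\to\frac1\pi\log(\varrho k)$. For large $D$, \eqref{tail} shows that the spectral measure of $\psi_x$ gives mass $O(e^{-\varepsilon D})$ to the complement of the set $\{g\ge x-D,\ T>0\}$. On this set \eqref{lowenergy} gives, for large $k$,
\[
|T^r-Y|\le Ck(e^{\pi D}/\varrho k)^3+o(1).
\]
Taking first $D$ and then $k$ large, it suffices to show that $\langle\psi_x,Y\psi_x\rangle$ converges for each fixed $k>1/\varrho$.

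Let $\beta=ix$. The quantity in question is the expectation of $|{++}\rangle\langle{++}|\otimes Y$ in $\xi(\beta)$. By \eqref{inverse}, every operator on the two added sites is a fixed polynomial in the entries of $\cT^\beta(\pm\beta)$ and $\cT^\beta(1\pm\beta)$. Furthermore
\[
t(\mu)=\tr_0\bigl(\cT_0^\beta(\mu)R_{01}(\beta-\mu)R_{02}(-\beta-\mu)\bigr),
\]
and for $\mu=\hf\pm iy$ the two $R$-matrices converge as $r\to\infty$. By Theorem \ref{vertex}{\bf b} and continuity in $\beta$, expectations of words in $\cT^\beta$ in the state $\xi(\beta)$ are given by the $D_n$. So $\langle\psi_x,Y\psi_x\rangle$ is a finite linear combination, with convergent coefficients, of entries of functions $D_n(\lambda_1\pm ix,\dots,\lambda_n\pm ix)$ at convergent points $\lambda_l$. It converges by Theorem \ref{unique}{\bf (ii)}.
\end{proof}

\section{The positivity of the amplitude}\label{s6}

To bound the low energy part of $\psi_{x_0}$ from below, we test it against $\psi_x$ with $x>x_0$. We need the dependence of such overlaps on $x$.

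\begin{lemma}\label{expansion}
Let $1\le x_0\le\Theta$, and let $\mu_1,\dots,\mu_n\in\hf+i[-\Theta,\Theta]$ satisfy $\sum_le^{-\varepsilon(\Theta-|\Im\mu_l|)}\le C_1$. Let
\[
v=\cT(\mu_1;X_1)\cdots\cT(\mu_n;X_n)\,\xi^{\mathbf b}(ix_0),\qquad\|X_l\|\le1 .
\]
Then for each $\ba$ and all $y\ge0$,
\[
e^{\pi\eta y/2}\langle\xi^\ba(i\Theta+iy),v\rangle=\sum_{0\le k\gamma<\pi/2}c_ke^{-k\gamma y}+O(e^{-\pi y/2}).
\]
The $c_k$ and the implied constant are bounded in terms of $C_1$ only.
\end{lemma}
\begin{proof}
\emph{The difference equation.} Put $\chi=\mathsf X(\mu_1)\cdots\mathsf X(\mu_n)\xi(ix_0)\in\mathsf W\otimes\cH$, where $\mathsf W$ is the space of its $2n+2$ legs. As in \eqref{dressed} we have $\chi=\tr_0(\cT_0(\beta)\cM_0(\beta))\chi$, with $\cM$ the monodromy matrix of these legs. Apply $U(\beta)$, and use that the last factor of $\cT^\beta_0(\beta)$ is the flip of the spaces $0$ and $1$. This gives
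\begin{equation}\label{Uchi}
U(\beta)\chi=\cM_1(\beta)\,t^\beta(\beta)U(\beta)\chi=\cM_1(\beta)\Phi(\beta)\chi .
\end{equation}

Let $K(u)=\langle\Omega,\Phi(u)\chi\rangle\in V\otimes V\otimes\mathsf W$, so that $K^{\bar\ba}(1+\beta)=\langle\xi^\ba(\beta),\chi\rangle$. By the first equation in \eqref{refl}, $K(1+u)=\check R(2u)K(1-u)$ continues $K$ to $0\le\Re u\le2$, $\Im u>0$. Combining \eqref{Uchi} at $\beta$ and $-\beta$ with Theorem \ref{vertex}{\bf b}, we obtain
\begin{equation}\label{qkz}
K(u+2)=M(u)K(u),\qquad M(u)=R_{12}(2u+2)\cM_2(-u)^{-1}R_{12}(2u)\cM_1(u)
\end{equation}
on the positive imaginary axis. This continues $K$ to the half-plane $\Im u>\Theta$.

\emph{Uniform bounds.} Regard each pair of legs as a $2\times2$ matrix. Norm $\mathsf W$ by the supremum of the pairings with tensor products of contractions, and take the maximum over the components in $V\otimes V$. By \eqref{bound2}, $K$ is uniformly bounded for $0\le\Re u\le2$ and $\Im u\ge1$.

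The matrix $M(u)$ is a product of $R$-matrices, and each of their limits $Z$ is an isometry. Put $w=u-i\Theta$. The coefficients in the expansion \eqref{expR} of a factor belonging to $\mu_l$, written in terms of $w$, are $O(e^{-\varepsilon(\Theta-|\Im\mu_l|)})$. Their sum is bounded by assumption. So $M$ has an expansion of the form \eqref{expR} in $w$, with uniformly bounded coefficients and error. Its constant term is
\[
\exp\bigl(-\tfrac{i\pi\eta}2\bigl(2\sigma^z_1\sigma^z_2+(\sigma^z_1+\sigma^z_2)\Sigma\bigr)\bigr),
\]
where $\Sigma$ is the sum of the spins of the legs. The function $K$ takes values in the $M$-invariant subspace $\sigma_1^z+\sigma_2^z+\Sigma=0$. There the constant term is the scalar $e^{i\pi\eta}$.

\emph{The solution.} We have $e^{2ik\gamma}\ne1$ for $0<k\gamma<\pi/2$. So we can solve recursively for uniformly bounded matrices $\Gamma_k$ such that $\Gamma(w)=1+\sum_{0<k\gamma<\pi/2}\Gamma_ke^{ik\gamma w}$ satisfies
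\[
e^{-i\pi\eta}\,\Gamma(w+2)^{-1}M(u)\Gamma(w)=1+O(e^{-\pi\Im w/2})
\]
for bounded $\Re w$ and large $\Im w$. Put $h(w)=e^{-i\pi\eta w/2}\Gamma(w)^{-1}K(u)$. Then $h=O(e^{\pi\eta\Im w/2})$ and
\[
h(w+2)-h(w)=O(e^{-\pi\Im w/2}\|h(w)\|).
\]
Suppose the left side is $O(e^{-\alpha\Im w})$ with $0<\alpha<\pi$. Cauchy's formula on a half-strip of width $2$, with the periodic kernel $(e^{i\pi(w-w')}-1)^{-1}$, then shows that $h$ is a constant up to $O(e^{-\alpha\Im w})$. We use this first with $\alpha=\pi(1-\eta)/2$, to see that $h$ is bounded, and then with $\alpha=\pi/2$. The lemma follows on setting $w=1+iy$.
\end{proof}

The next formula agrees with the overlap of Kondo ground states predicted by Lukyanov, Saleur, Jacobsen and Vasseur \cite{LSJV}, with one factor $F_+$ for each inserted site.

\begin{lemma}\label{overlap}
For real $y$ we have $\langle\psi_{x_0+y},\psi_{x_0}\rangle\to\frac14F_+(\hf+\frac{iy}2)^2$ as $x_0\to\infty$.
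\end{lemma}
\begin{proof}
Take $n=0$ in the preceding proof. Label the legs of $\xi(\beta_0)$ by $3$ and $4$, where $\beta_0=ix_0$. Then $\cM_0(u)=R_{04}(u+\beta_0)R_{03}(u-\beta_0)$. Let $k(w)$ be a subsequential limit of $K(\beta_0+w)$. It is bounded and holomorphic for $0<\Re w<2$. By \eqref{qkz} its boundary values satisfy
\[
k(w+2)=Z_{12}Z_{23}R_{24}(w)Z_{12}Z_{14}R_{13}(w)\,k(w).
\]
On the weight space $\sigma^z_1+\sigma^z_3=\sigma^z_2+\sigma^z_4=0$ this matrix is $R_{24}(w)R_{13}(w)$.

Let $k_{ab}$ be the pairing of $k$ with $c_a$ in the spaces $1,3$ and with $c_b$ in the spaces $2,4$. Then $k_{ab}(w+2)=ab\,\rho_a(w)\rho_b(w)k_{ab}(w)$. By \eqref{Feq} the quotient $k_{ab}(w)/(F_a(w/2)F_b(w/2))$ is entire, and periodic or antiperiodic with period $2$. By \eqref{Fasym} it is constant for $a=b=+$, and it tends to zero, hence vanishes, in the other three cases. Finally $k_{++}(1)=\lim\|\xi(\beta_0)\|^2=1$. So the component $({-}{-}{+}{+})$ of $k(1+iy)$ is as claimed.
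\end{proof}

\begin{proposition}\label{positive}
We have $A>0$.
\end{proposition}
\begin{proof}
By Lemma \ref{expansion} with $n=0$ and $\Theta=x_0$, the limit
\[
c(x_0)=\lim_{y\to\infty}e^{\pi\eta y/2}\langle\psi_{x_0+y},\psi_{x_0}\rangle
\]
exists uniformly in $x_0$. Lemma \ref{overlap} and \eqref{Fasym} show that $c(x_0)\to C_+^2/4>0$ as $x_0\to\infty$.

Choose an integer $L$ with $(1-\delta_0)^L\le e^{-\pi}$. For a positive integer $\Theta$ put
\[
Y_\Theta=\prod_{|j|<\Theta}t(\hf+ij)^{2L(\Theta-|j|)} .
\]
Then $0\le Y_\Theta\le\min(1,e^{-\pi(\Theta-g)})$. The factors of $Y_\Theta$ satisfy the hypothesis of Lemma \ref{expansion}, with $C_1$ independent of $\Theta$. Let $x_0=\Theta-\theta\ge1$ with $\theta>0$, and set
\[
f(y)=e^{\pi\eta y/2}\langle\psi_{\Theta+y},Y_\Theta\psi_{x_0}\rangle .
\]
Write $1-Y_\Theta$ as a finite sum of terms $(1-t(\mu))Y'$, with $Y'$ a product of transfer matrices. By \eqref{tail} and Lemma \ref{expansion}, each term contributes $o(1)$ to $f(y)$ as $y\to\infty$. Hence $f(\infty)=e^{-\pi\eta\theta/2}c(x_0)$.

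Choose finitely many numbers $\alpha_0,\alpha_1,\dots$ with $\sum_l\alpha_le^{-k\gamma l}=\delta_{k0}$ for $0\le k\gamma<\pi/2$. Lemma \ref{expansion} gives $f(\infty)=\sum_l\alpha_lf(\theta+l)+O(e^{-\pi\theta/2})$. By the Cauchy-Schwarz inequality,
\[
e^{-\pi\eta\theta/2}|c(x_0)|\le Ce^{\pi\eta\theta/2}\|Y_\Theta\psi_{x_0}\|+Ce^{-\pi\theta/2}.
\]
Since $\eta<1$, it follows that $\|Y_\Theta\psi_{x_0}\|\ge ce^{-\pi\eta\theta}$ when $\theta$ and $x_0$ are large. Lemma \ref{plateau} now gives
\[
|F_0(ix_0)|\,\|Y_\Theta\psi\|\ge ce^{-\pi\eta\theta}-Ce^{-\pi\theta}.
\]
Fix $\theta$ so large that the right side is positive. We conclude that
\begin{equation}\label{lower}
\liminf_{\Theta\to\infty}e^{\pi\eta\Theta}\|Y_\Theta\psi\|^2>0 .
\end{equation}

Let $\nu$ be the spectral measure of $\psi$. For large $l$ and even $r\asymp e^{\pi l}$, \eqref{gapbounds} and \eqref{spectral} give
\begin{equation}\label{nu}
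\nu(g\ge l)\le CG(r+1).
\end{equation}
If $A=0$, then $\nu(g\ge l)=o(e^{-\pi\eta l})$, and so
\[
\|Y_\Theta\psi\|^2\le\sum_{l\le\Theta}e^{-2\pi(\Theta-l)}\nu(g\ge l)=o(e^{-\pi\eta\Theta}).
\]
This contradicts \eqref{lower}.
\end{proof}

Theorem \ref{main} follows from \eqref{spectral} and Propositions \ref{exists} and \ref{positive}.

\section{The six-vertex model}\label{s7}

Consider the six-vertex model with weights $a=b=s(\hf)$ and $c=1$ on an infinite cylinder of even perimeter $N$. Insert a source and a sink of two arrows on horizontal edges that are $m$ columns and $n$ rows apart. As $N\to\infty$, the ratio of the partition functions with and without these defects converges by Theorem \ref{unique} to
\[
G(m,n)=\langle\psi,t(0)^mT^{n-1}\psi\rangle .
\]

\begin{theorem}
As $n\to\infty$ we have $G(m,n)\sim A(m^2+n^2)^{-\eta/2}$, uniformly for bounded $m/n$.
\end{theorem}
\begin{proof}
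For even $r$ we have $\int_{T<0}T^rd\nu\le G(r+1)-G(r+2)=o(r^{-\eta})$. So the negative part of $T$ is negligible.

Fix a real $y$. Put $b(u)=\cT_{+-}(u)\Omega$ and $Y=\max(t(\hf+iy),0)^r$. Translation invariance of the $D_n$ gives $\|Yb(\hf+iy)\|^2\sim A(2r)^{-\eta}$. By \eqref{fusion2} we have $b(1+\beta)=t(\beta)^{-1}b(\beta)$. So \eqref{gapbounds}, translated by $iy$, gives
\[
\|Yb(1+\beta)-Yb(\beta)\|\le C_ye^{\pi|\beta|}/r .
\]
Cauchy's formula with the kernel $\cot\pi(u-\hf-iy)-\cot\pi(u-\hf)$ yields $\|Yb(\hf+iy)-Y\psi\|=O(1/r)$. Hence $\|Y\psi\|^2\sim A(2r)^{-\eta}$ as well.

By \eqref{nu} we have $\nu(g\ge l)\le Ce^{-\pi\eta l}$. So the set $g\le\frac1\pi\log r-D$ makes a relative contribution that tends to zero as $D\to\infty$. On its complement we may replace $t(u)^r$ by the exponential in \eqref{lowenergy}. Since $y$ was arbitrary, we obtain
\[
r^\eta\int_{g\ge1,\ \sigma=+}e^{-r(zp_++z'p_-)}\,d\nu\longrightarrow A(zz')^{-\eta/2}
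\]
for all $z,z'>0$. The left side is holomorphic and locally uniformly bounded for $\Re z,\Re z'>0$. By Vitali's theorem the convergence is locally uniform on this domain. Take $r=n$, $z=1+im/n$ and $z'=\bar z$, and apply \eqref{lowenergy} at $v=0$ and $v=-\hf$.
\end{proof}

\end{document}
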